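# Smaller Ramsey numbers for Brauer configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_k(r)$ be the least $N$ such that every $r$-colouring of $[N]=\{1,\dots,N\}$ contains a monochromatic set $\{x,x+d,\dots,x+(k-1)d,\ d\}$. We prove that $B_k(r)\le\exp\exp(C_kr)$ for every $k$, and that $B_3(r)\le\exp(r^C)$. The second bound removes an exponential and is sharp up to the value of $C$.

## 1. Introduction

Colouring by dyadic intervals gives $B_k(r)\ge2^r$. Chapman and Prendiville [1] proved
$$B_k(r)\le\exp\exp(r^{C_k}),\qquad B_3(r)\le\exp\exp(Cr\log^2r),$$
with $C_k$ doubly exponential in $k$. Sanders [11] independently obtained a bound of the first shape for every partition regular system. To our knowledge these remain the best bounds over the integers for $k\ge3$.

Single exponential bounds are known for one equation [2, 12]. Prendiville [10] proved one for the analogue of $B_3$ in $\mathbb F_3^n$. The recent bounds in Szemerédi's theorem due to Leng, Sah and Sawhney [8] and to OpenAI [9] do not apply directly, since the odd numbers contain no Brauer configuration.

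**Theorem 1.** For integers $k\ge2$ and $\lambda\ge1$ there is $C=C(k,\lambda)$ such that, if $N\ge\exp\exp(Cr)$, every $r$-colouring of $[N]$ contains a monochromatic set $\{x,x+d,\dots,x+(k-1)d,\ \lambda d\}$. In particular $B_k(r)\le\exp\exp(C_kr)$.

**Theorem 2.** There is an absolute constant $C$ such that $B_3(r)\le\exp(r^C)$ for all $r\ge2$. Hence $\log\log B_3(r)\asymp\log r$.

By the deduction in [1, §5], Theorem 1 also improves the bound for Lefmann's quadrics in [1, Theorem 1.3] to $\exp\exp(Cr)$. We do not obtain a single exponential bound for $k\ge4$, and we do not track the dependence on $k$.

Theorem 1 uses the maximal translate densities of [1] and the Heath-Brown–Szemerédi increment in the form developed in [8]. The new step is to increment many colours on translates of one progression. A concave potential then pays for the loss in length.

Theorem 2 is proved by density increment on quadratic Bohr sets, following Prendiville's finite field strategy [10]. The main tool is a relative inverse theorem, Theorem 9, whose correlation bound is independent of both the linear and the quadratic rank. Its outline follows Gowers [3] and Green and Tao [4]. A rank-independent inverse theorem for linear Bohr sets is due to Green and Tao [6]. Keeping higher-degree precision independent of lower-degree precision is also central to [9]. We use no result of [6], [9] or [10].

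Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. On $\mathbb T^K$, $\|\cdot\|$ is the sup-norm distance to $0$.

## 2. Proof of Theorem 1

In this section constants may depend on $k$ and $\lambda$. We quote four results.

**(A)** [7, Theorem 1.2]. Let $f:[M]\to[-1,1]$ have $\|f\|_{U^k[M]}\ge\varepsilon$, where $\varepsilon<1/2$. Then $f$ has correlation at least $1/R$ with a nilsequence of degree $k-1$ whose dimension, complexity and Lipschitz norm are at most $R=\exp((\log(2/\varepsilon))^{O(1)})$.

**(B)** [8, Lemma 2.1]. Take at most $R$ polynomial orbits of degree $k-1$, on nilmanifolds of dimension and complexity at most $R$. For some $\theta\ge R^{-O(1)}$, $[M]$ can be partitioned into at most $2M^{1-\theta}$ progressions, on each of which every orbit has diameter at most $\exp(R^{O(1)})M^{-\theta}$.

**(C)** [1, Corollary 3.6]. Let $f,F:[M]\to[0,1]$ and $S\subseteq[M]$. Replacing $f$ by $F$ changes $\sum_x\sum_{d\in S}\prod_{j=0}^{k-1}f(x+jd)$ by $O(M^2\|f-F\|_{U^k[M]})$.

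**(D)** [1, Lemma 3.7]. Put $\delta_{q,M}(A)=\max_a|A\cap(a+q[M])|/M$. Then $\delta_{qq',M'}(A)\ge(1-q'M'/M)\,\delta_{q,M}(A)$.

**Lemma 3.** Let $c=1/(24k)$, $u\ge2$, $R=\exp((\log4u)^C)$ with $C$ large, and $M\ge e^R$. Take at most $u$ functions $f_i:[M]\to\{0,1\}$ with means $\delta_i\ge1/u$. Suppose that for each $i$ there is $S_i\subseteq[M/2k]$, with $|S_i|\ge M/u$, such that no $k$-term progression in the support of $f_i$ has difference in $S_i$.

Then there is a single $q'$ such that each $f_i$ has mean at least $(1+c)\delta_i$ on some progression in $[M]$ of difference $q'$ and length at least $M^{1/R}$.

*Proof.* Fix $i$ and drop it from the notation. Let $\varepsilon=c'u^{-k-1}$ with $c'$ small. We construct $F:[M]\to[0,1]$ such that, with $W=(F-(1+c)\delta)_+$,
$$\|f-F\|_{U^k[M]}\le\varepsilon,\qquad\mathbb E(f-F)W\ge-\varepsilon.$$

Start with $F=0$. If the first condition fails, (A) gives a real nilsequence $\psi$ with $|\psi|\le1$ and $\mathbb E(f-F)\psi\ge\tau$, where $\tau=\exp(-(\log4u)^{O(1)})\le\varepsilon$. If the second fails, take $\psi=-W$. Replace $F$ by the truncation of $F+\tau\psi$ to $[0,1]$.

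Each step lowers $\mathbb E(f-F)^2$ by at least $\tau^2$, so there are at most $\tau^{-2}$ steps. A step of the second kind applies a 1-Lipschitz map to $F$. Hence the oscillation of the final $W$ on any set is at most the sum of the oscillations of the nilsequences used.

We claim that $\mathbb EW\ge c\delta$. Otherwise, since $\mathbb EF=\delta+O(\varepsilon)$, the nonnegative function $(1+c)\delta-(F-W)$ has mean at most $3c\delta$. So $F<\delta/2$ at no more than $6cM$ points. For each $d\in S$, at least $M/4$ values of $x$ then satisfy $\prod_jF(x+jd)\ge(\delta/2)^k$. This contradicts (C).

Put $g_i=(f_i-(1+c)\delta_i)W_i$, extended by zero outside $[M]$, and $\sigma=c^2/(4u^2)$. Then
$$\mathbb E_{[M]}g_i\ge\mathbb EW_i^2-\varepsilon\ge2\sigma.$$
Choose $t_1,\dots,t_J$ independently and uniformly in $(-M,M]\cap\mathbb Z$, where $J=\lceil(8u/\sigma)^2\rceil$. By the second moment bound, some choice makes
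$$E(n)=\sum_i\Bigl|\frac1J\sum_jg_i(n+t_j)-\frac12\mathbb E_{[M]}g_i\Bigr|$$
have mean at most $2u/\sqrt J\le\sigma/4$ on $[M]$.

Apply (B) to all the nilsequences used, for all $i$, shifted by all the $t_j$. The parts on which $E$ has mean above $\sigma/2$ cover less than half of $[M]$. The parts shorter than $M^\theta/4$ cover at most half. Let $P$ be a remaining part.

For each $i$, some $j$ satisfies $\sum_{P+t_j}g_i\ge\sigma|P|/2$. On $P_i=(P+t_j)\cap[M]$ the function $W_i$ oscillates by at most $\sigma/8$. Therefore
$$\sum_{P_i}(f_i-(1+c)\delta_i)\ge\sigma|P|/4\ge M^{1/R}.$$
All the $P_i$ have the same difference as $P$. ∎

*Proof of Theorem 1.* Suppose the colour classes $A_1,\dots,A_r$ avoid the configuration. For $qM\le N$ define
$$\mathcal P(q,M)=\sum_i\delta_{q,M}(A_i)^{1/2}\in[0,r].$$
Assume that $\log\log M\ge C_1r$, with $C_1$ large.

The disjoint sets $S_i=\{d\in[M/2k\lambda]:\lambda qd\in A_i\}$ have total size $\gg M$. The sum of $u^{-1/4}$ over powers of two converges. So there are $u\ge2$ and a set $I$ of colours with
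$$u^{3/4}\ll|I|\le u,\qquad|S_i|\ge M/u\quad(i\in I).$$
In particular $u\ll r^{4/3}$, and $\delta_{q,M}(A_i)\ge1/u$ for $i\in I$.

Apply Lemma 3 to the colours in $I$, each on its densest translate of $q[M]$, and set $M'=\lfloor M^{1/2R}\rfloor$. By (D), passing to $(qq',M')$ multiplies every maximal density by at least $1-2M^{-1/2R}$. Those with $i\in I$ gain a further factor $1+c$.

Thus $\mathcal P$ increases by $\gg|I|u^{-1/2}\gg u^{1/4}$. Meanwhile $\log\log M$ decreases by at most $\log4R\ll u^{1/4}$. Consequently $\log\log M+C_2\mathcal P$ does not decrease, for a suitable constant $C_2$.

Start from $(1,N)$ with $\log\log N\ge(C_1+C_2)r$. The assumption on $M$ then holds at every step, so $\mathcal P$ grows without bound. This is a contradiction. ∎

## 3. Boxes, weights and regular forms

The rest of the paper proves Theorem 2. From now on **implied constants are absolute**, and in particular independent of the dimensions $D$ and $K$ below. The parameter $\eta$ will be $r^{-C}$ for a large integer $C$.

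### Boxes

A *box* is a set $P=\mathbb Z^D\cap\prod_a[-L_a,L_a]$ with integer *sides* $L_a$. For $0<\kappa\le1$, define $P_\kappa$ by replacing each $L_a$ with $\kappa L_a$. Then $|P_\kappa|\ge(\kappa/3)^D|P|$. Translation by an element of $P_\kappa$ changes the uniform measure on $P$ by $O(D\kappa)$ in total variation.

For $\theta\in\mathbb T^D$ put $|\theta|_P=\max_aL_a\|\theta_a\|$. Then
$$\|\theta\cdot x\|\le D\kappa|\theta|_P\quad(x\in P_\kappa),\qquad|\mathbb E_{x\in P_\kappa}e(\theta\cdot x)|\le\frac1{2\kappa|\theta|_P}.\tag{1}$$

A *sub-box* $(\Phi,P')$ of $P$ consists of a box $P'\subseteq\mathbb Z^{D'}$ and a homomorphism $\Phi:\mathbb Z^{D'}\to\mathbb Z^D$ mapping $P'$ injectively into $P$. Its *dimension* is $D'$ and its *index* is $|P|/|P'|$. By convexity, $\Phi(P'_\kappa)\subseteq P_\kappa$.

**Lemma 4.** Let $\theta_1,\dots,\theta_n\in\mathbb T^D$, $m=D+n$, $\kappa<1/2$ and $R\ge2$. There is a sub-box $(\Phi,P')$ with image in $P_\kappa$, dimension at most $m$, all sides at least $R$, and index at most $(mR/\kappa)^{O(m)}$. Moreover each $\theta_j\cdot\Phi u$ is congruent mod 1 to a real linear form bounded by $\kappa$ on $P'$.

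*Proof.* Delete any zero sides of $P$ and lift the $\theta_j$ to $\mathbb R^D$. The lattice $\{(x,(\theta_j\cdot x-b_j)_j):x\in\mathbb Z^D,\ b\in\mathbb Z^n\}$ has covolume 1. Let $v_j$ attain its successive minima $\lambda_j$ for the body $\prod_a[-\kappa L_a,\kappa L_a]\times[-\kappa,\kappa]^n$. Minkowski's second theorem gives $\prod_j\lambda_j^{-1}\ge\kappa^m\prod_aL_a$.

Take sides $\lfloor1/(m\lambda_j)\rfloor$, and let $\Phi u$ be the $\mathbb Z^D$ component of $\sum u_jv_j$. This is injective on the box because $2\kappa<1$. Finally delete the sides smaller than $R$. ∎

### Weights

Let $\mathbb S\le\mathbb T^K$ be a closed connected subgroup, with Haar probability measure. Multiplication by a nonzero integer preserves this measure. A positive function $\Psi$ is *$w$-slow* if $\Psi(y+y')\le e^{\|y'\|/w}\Psi(y)$ for all $y,y'$.

Covering by cubes shows that the set $\|y\|\le t$ has measure at least $(t/2)^K$ for $t\le1$. It also shows that doubling $t$ multiplies this measure by at most $4^K$. In particular, for $w\le1$, a $w$-slow probability density on $\mathbb S$ is at most $3(2/w)^K$.

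Given $w=w_{-1}\le1$, put $w_j=(\eta/100K)^{j+1}w$ for $0\le j\le3$. Let $\rho_j$ be the probability density on $\mathbb S$ proportional to $e^{-\|y\|/w_j}$. The doubling bound gives $\int\rho_j(y)e^{\|y\|/2w_j}\,dy\le4^K$. By Jensen's inequality,
$$\int\rho_j(y)e^{10\|y\|/w_{j-1}}\,dy\le1+\eta.\tag{2}$$
Hence $\Psi*\rho_j=(1+O(\eta))\Psi$ pointwise whenever $\Psi$ is $w_{j-1}/2$-slow.

### Regular forms

Call a $\mathbb T$-valued bilinear or quadratic form with coefficients $\beta_{ab}$ *$R$-major on $P$* if, for every $a,b$, some $1\le n\le R$ satisfies $\|n\beta_{ab}\|\le R/(L_aL_b)$.

**Lemma 5.** Let $R\ge2$ and let the sides of $P$ exceed a large power of $R$. A bilinear form $\beta$ is $R^{O(1)}$-major on $P$ if either of the following holds:

1. for some $\theta$, at least $|P|/R$ points $x\in P$ satisfy $|\beta(x,\cdot)-\theta|_P\le R$;
2. $|\mathbb E_{x,y\in P}b(x)b'(y)e(\beta(x,y))|\ge1/R$ for some 1-bounded $b,b'$.

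*Proof.* Vinogradov's lemma [5, Lemma 3.2] says the following. Let $L$ exceed a large power of $1/\delta$. If $\alpha m$ lies in an arc of length $\varepsilon\le\delta/2$ for $\delta L$ values $m\in[L]$, then $\|n\alpha\|\ll\varepsilon\delta^{-O(1)}/L$ for some $1\le n\ll\delta^{-O(1)}$.

In case 1, fix all coordinates except $x_a$ and apply this to $\beta_{ab}$. Case 2 reduces to case 1 by Cauchy–Schwarz in $y$ and (1). ∎

Let $Q(x)=\sum_{a\le b}Q_{ab}x_ax_b$ have coefficients in $\mathbb S$, and put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. Every character $\gamma:\mathbb S\to\mathbb T$ is the restriction of some $\lambda\in\mathbb Z^K$. The least possible $\|\lambda\|_\infty$ is its *height*. Call $Q$ *$X$-regular* if all sides of $P$ are at least $X$ and no nonzero $\gamma$ of height at most $X$ makes $\gamma Q$ $X$-major.

### Standing assumptions

Through Section 6, assume that $D,K\ge1$ and that $Q$ is $X$-regular, with $X=\exp(p^{C_*})$. Here $p\ge2$ bounds
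$$r,\quad1/\eta,\quad K,\quad D,\quad\log(1/w),\quad\log(1/\sigma),$$
where $\sigma$ is introduced in Section 6. The absolute constant $C_*$ is chosen last. We use the following terms.

- A quantity is *moderate* if it is at most $\exp(p^{O(1)})$, with the exponent independent of $C_*$.
- A quantity is *negligible*, written $o(1)$, if it is below the reciprocal of any prescribed moderate quantity once $C_*$ is large. Only boundedly many such prescriptions occur.
- A *patch* is a translate of $P_\kappa$ with $1/\kappa$ moderate.
- A patch is *much smaller* than another if the ratio of their scales is sufficiently small in terms of the moderate quantities already fixed. The resulting translation errors are as small as we require, and we absorb them without comment.
- We write $\theta\approx\theta'$ if $|\theta-\theta'|_P$ is moderate. A *ball* is a $|\cdot|_P$-ball of moderate radius.

Below, $q,q'$ denote polynomials with coefficients in $\mathbb S$ and quadratic part $Q$. A *test function* is a function on a bounded power of $\mathbb S$ with moderate supremum and Lipschitz constant. Let $\gamma\ne0$ have moderate height.

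**(E1)** For each $\theta$, the relation $\gamma B(x,\cdot)\approx\theta$ holds for a negligible proportion of $x$ in any patch.

**(E2)** If $S,S'$ have moderate index in translates of $P$ and $b,b'$ are 1-bounded, then $\mathbb E_{x\in S,y\in S'}b(x)b'(y)e(\gamma B(x,y))=o(1)$.

**(E3)** Let $(\Phi,P')$ have moderate index and dimension $p^{O(1)}$. For a test function $\Psi$ and an affine map $\ell$ into $\mathbb S$, uniformly in $\theta$,
$$\mathbb E_{u\in P'}\Bigl(\Psi(q(\Phi u),\ell(u))-\int\Psi(y,\ell(u))\,dy\Bigr)e(\theta\cdot u)=o(1).$$

**(E4)** Let $\iota,\iota'\in\{\pm1,\pm2\}$ and let $1/\kappa\ge2$ be moderate. For all but a negligible proportion of $h$ in any patch, the average of a test function $\Psi(q(x),q'(x+\iota'h))$ over any translate of $\iota P_\kappa$ is $\iint\Psi+o(1)$.

Statements (E1) and (E2) follow from Lemma 5. For the other two, Lipschitz extension and Fejér summation reduce test functions, to any prescribed moderate accuracy, to moderately many characters of moderate height.

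For (E3), replace $u$ by $u+u'$ with $u'\in P'_\kappa$ and $\kappa$ small, and apply (E2). For (E4), a character $(\gamma,\gamma')$ with $\gamma+\gamma'\ne0$ is handled by (E3). Any other nonzero character gives a linear phase, which is handled by (E1) and (1).

### A convolution estimate

**Lemma 6.** Let all functions be finitely supported on a lattice. For $j=1,2$ suppose that $|u_j|^2\le m_jn_j$, where $m_j,n_j\ge0$, $\sum m_j\le M$, and $n_j\le1+e_j$ with $\|\hat e_j\|_\infty\le\tau$. Then
$$\Bigl|\sum_{z,v}\psi(z)u_1(v)u_2(v+z)\Bigr|^2\le M^2\|\hat\psi\|_\infty^2+\tau M\|\psi\|_2^2(M+\|u_2\|_2^2).$$

*Proof.* For any $U$, Cauchy–Schwarz gives
$$\Bigl|\sum u_jU\Bigr|^2\le M\sum n_j|U|^2\le M(\|U\|_2^2+\tau\|\hat U\|_1^2).$$
Apply this with $j=1$ and $U(v)=\sum_z\psi(z)u_2(v+z)$, for which $\|\hat U\|_1\le\|\psi\|_2\|u_2\|_2$. Since $\|U\|_2^2=\sum u_2\,(\psi*\bar U)$, the case $j=2$ gives $\|U\|_2^2\le M(\|\hat\psi\|_\infty^2+\tau\|\psi\|_2^2)$. Combine the two bounds. ∎

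In our applications $M\|\psi\|_2^2$ and $\|u_2\|_2^2/M$ are moderate, and $\tau/M=o(1)$ by (E3). The sum is then at most $M(\|\hat\psi\|_\infty+o(1))$ in modulus.

## 4. Approximately additive maps

A *defect* of $F:S\to\mathbb T^D$ is a value $\sum_{i=1}^6F(x_i)-\sum_{i=1}^6F(x_i')$ with $\sum x_i=\sum x_i'$. By working at separated scales, the next two lemmas avoid density losses exponential in $D$.

**Lemma 7.** Let $Y$ be a patch, let $Z=P_\kappa$ be much smaller, and let $E\subseteq Z\times Y$ have density at least $\delta\ge p^{-O(1)}$. Suppose that, for each $h$, the set
$$\{F(x)+G(y):(x,y)\in E,\ y-x=h\}$$
is covered by $J$ balls. Then some set $S\subseteq Z$ of non-isolated vertices of $E$ has density $\gg\delta$ in a patch, and the defects of $F|_S$ are covered by $(2J/\delta)^{O(1)}$ balls.

*Proof.* Round $F$ and $G$ into $\prod_a(L_a^{-1}\mathbb Z/\mathbb Z)$. In this group the ball $U_\tau$ about $0$ of integer radius $\tau$ has $(2\tau+1)^D$ elements.

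We use a packing principle. If each point of a set is within $\tau$ of at least a proportion $1/J'$ of a fixed multiset, then the set is covered by $J'$ balls of radius $2\tau$.

By the lemma on paths of length three [13, §6.4], there are $Z'\subseteq Z$ and $Y'\subseteq Y$ of density $\gg\delta$ such that every $x\in Z'$ and $y\in Y'$ are joined by $\gg\delta^{O(1)}|Y||Z|$ paths $x,y_1,x_1,y$ in $E$. By averaging, choose successively much smaller patches $Z_1,Z_2$ in which $S_1=Z'\cap Z_1$ and $S=S_1\cap Z_2$ respectively have density $\gg\delta$.

Fix $h$, and let $x\in S_1$ and $y\in Y'$ satisfy $y-x=h$. Each path writes $F(x)+G(y)$ as an alternating sum of three edge values, with differences
$$h_1=y_1-x,\qquad h_2=y_1-x_1,\qquad h_3=y-x_1.$$
Distinct paths from $x$ to $y$ give distinct triples. Given $h$, a triple is determined by $h_1\in Y-Z$ and $h_3-h\in Z_1-Z$, so there are at most $4|Y||Z|$ triples. By the packing principle, these values $F(x)+G(y)$ are covered by $J_1=(2J/\delta)^{O(1)}$ balls, of radius $\tau$ say.

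Put
$$\mathcal A=\{(y,\theta):y\in Y',\ \theta\in G(y)+U_{D\tau}\},\qquad\mathcal B=\{(-x,F(x)):x\in S_1\}.$$
Then $|\mathcal A+\mathcal B|\le2|Y|J_1|U_{(D+1)\tau}|\le J_2|\mathcal A|$, with $J_2\ll J_1/\delta$. Plünnecke's theorem [13, §6.5] gives a nonempty $\mathcal A'\subseteq\mathcal A$ with $|\mathcal A'+7\mathcal B|\le J_2^7|\mathcal A'|$.

Two translates of $\mathcal A'$ are disjoint if the translating points have equal first coordinates and second coordinates more than $2D\tau$ apart. So $J_2^7$ balls cover each set
$$\Sigma_z=\Bigl\{\sum_{i=1}^7F(x_i):x_i\in S_1,\ \sum x_i=z\Bigr\}.$$

Adding any element of $S_1$ to both sides of a relation shows that each defect of $F|_S$ lies in $\Sigma_z-\Sigma_z$ for at least $|S_1|$ values $z\in Z_1+6Z_2$. Since $|Z_1+6Z_2|\le2|Z_1|$, the packing principle finishes the proof. ∎

**Lemma 8.** Let $p^{-O(1)}\le\delta\le1/2$. Let $H$ have density at least $\delta$ in a patch, and suppose that $1/\delta$ balls cover the defects of $\xi:H\to\mathbb T^D$. Then there is a moderate $\tau$ with the following property.

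For every moderate $R$ there is a sub-box $(\Phi,P')$ of moderate index, dimension at most $D+\delta^{-O(1)}$ and sides at least $R$, together with $h_0,\xi_0$ and a homomorphism $\Xi$, such that
$$h_0+\Phi t\in H,\qquad|\xi(h_0+\Phi t)-\xi_0-\Xi t|_P\le\tau$$
for a proportion $\delta^{O(1)}$ of $t\in P'$.

*Proof. Removing the defects.* Let the balls have radius $\tau_0\ge1$ and put $\kappa=1/(100D\tau_0)$. Call a centre $v$ *far* if $|v|_P>10/\kappa$. By (1), a far $v$ has $\|v\cdot u\|>1/10$ for at least a third of $u\in P_\kappa$. So there are $u_1,\dots,u_n\in P_\kappa$, with $n\ll\log(1/\delta)$, such that every far centre has $\|v\cdot u_i\|>1/10$ for some $i$.

Pass to $H'\subseteq H$, of density $\delta_1\ge\delta^{O(1)}$, on which each $\xi(h)\cdot u_i$ stays in an arc of length $1/200$. No defect of $\xi|_{H'}$ lies in a ball with a far centre. Hence every defect has norm at most $\tau_1=\tau_0+10/\kappa$.

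*Bogolyubov's argument.* Let $H''\subseteq H'$ have density at least $\delta_1/2$ in a much smaller patch. Let $\mu$ be the uniform probability measure on $H''$ and put $g=1_{H'}*\mu$. Then $\|g\|_2^2\ge\delta_1|H'|/2$. So the set $\Theta=\{\theta:|\hat\mu(\theta)|^2\ge\delta_1/8\}$ carries at least three quarters of $\int|\hat g|^2$.

By (1), sufficiently separated frequencies give almost orthogonal characters on the smaller patch. Bessel's inequality therefore shows that $O(\delta_1^{-2})$ balls cover $\Theta$.

Apply Lemma 4 to their centres, at a much smaller scale and with sides at least $4R$. For $t\in P'$ we get $\cos(2\pi\theta\cdot\Phi t)\ge1/2$ on $\Theta$. Thus $\sum_hg(h)g(h+\Phi t)>0$, and $\Phi t=h_1+h_2-h_3-h_4$ for some $h_i\in H'$. Define $\xi^*(t)=\xi(h_1)+\xi(h_2)-\xi(h_3)-\xi(h_4)$. This map is additive on $P'$ up to errors of norm $\tau_1$.

*Correction to a homomorphism.* Suppose $\psi:\{0,\dots,L\}\to\mathbb T$ is additive up to $\varepsilon<1/100$. After subtracting $m\psi(1)$ from $\psi(m)$, it lifts to a real function with $|\psi(0)|\le\varepsilon$ and increments at most $\varepsilon$.

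The real error $\psi(m+m')-\psi(m)-\psi(m')$ is within $\varepsilon$ of an integer, and it moves by at most $2\varepsilon$ when $m$ increases by 1. So it is always at most $\varepsilon$. Subtract a linear function to make $\psi(L)=0$. If $|\psi|$ is maximal at $m$, doubling $m$ or $L-m$ shows that $|\psi(m)|\le3\varepsilon$.

Apply this to the $a$-th coordinate of $\xi^*$ along each axis, with $\varepsilon=\tau_1/L_a$. We obtain $\Xi$ with $|\xi^*(t)-\Xi t|_P\ll(D+\delta^{-O(1)})\tau_1$ on $P'$. This bound does not depend on $R$.

Finally, $H'$ has density at least $\delta_1/2$ on some translate $h_0+\Phi(P'_{1/2})$. There the differences of $\xi$ agree with $\xi^*$ up to $\tau_1$. So $(\Phi,P'_{1/2})$ is the required sub-box. ∎

## 5. A relative inverse theorem

**Theorem 9.** Let $\delta\le1/2$ and $\eta\le\delta^C$, with $C$ a large absolute constant. Let $V,W$ be patches and let $f,f'$ be 1-bounded. Put $a=f\rho_2(q)$, $b=f'\rho_2(q')$ and $a_y=f\rho_3(q-y)$. Suppose that
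$$\mathbb E_{h\in W}\sup_\theta|\mathbb E_{x\in V}a(x)b(x+h)e(\theta\cdot x)|\ge\delta.$$
Then there is a sub-box $(\Phi,P')$ of moderate index and dimension at most $D+\delta^{-O(1)}$, with image in a box much smaller than $V$, such that
$$\int\rho_2(y)\,\mathbb E_{x\in V}\sup_\chi|\mathbb E_{u\in P'}a_y(x+\Phi u)e(\chi(u))|\,dy\ge\delta^{O(1)}.$$
Here $\chi$ ranges over $\mathbb T$-valued polynomials of degree at most two.

*Proof.* Write $\nu=\rho_2(q)$ and $\nu'=\rho_2(q')$. By (E4), there are $H\subseteq W$ of density at least $\delta/5$ and $\phi:H\to\mathbb T^D$ such that, for $h\in H$,
$$\mathbb E_{x\in V}\nu(x)\nu'(x+h)\le2,\qquad|\mathbb E_{x\in V}a(x)b(x+h)e(\phi(h)\cdot x)|\ge\delta/2.\tag{3}$$

Let $[x]$ denote the linear map $u\mapsto q(x+u)-q(x)-Q(u)$, and define $[x]'$ likewise from $q'$. Each is $B(x,\cdot)$ plus a fixed linear map. Thus $\langle y-x\rangle:=[y]'-[x]$ depends only on $y-x$.

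Call a character $\gamma$ *admissible* if it has moderate height and
$$|1-e(\gamma y)|\le\delta^{-O(1)}(e^{\|y\|/w_2}-1)\qquad(y\in\mathbb S).$$
There are moderately many admissible characters, and bounded signed sums of them are admissible. The inequality holds whenever $|\hat\rho_2(\gamma)|\ge\delta^{O(1)}$, because $\|\rho_2(\cdot+y)-\rho_2\|_1\le e^{\|y\|/w_2}-1$.

For a quadruple $(x_1,x_2,y_1,y_2)$ put $\square\phi=\sum_{i,j}(-1)^{i+j}\phi(y_j-x_i)$.

**Step 1: additivity modulo the old forms.** *Let $H'\subseteq H$ have density $\delta^{O(1)}$ in a patch $Y$, and let $Z=P_\kappa$ be much smaller than $Y$ and $V$. For a proportion $\delta^{O(1)}$ of the quadruples in $Z^2\times Y^2$, all $y_j-x_i$ lie in $H'$ and*
$$\square\phi\approx\gamma_1[x_1]+\gamma_2[x_2]+\gamma_3[y_1]'+\gamma_4[y_2]',\tag{4}$$
*where the $\gamma_i$ are admissible and sum to zero.*

By (3) and translation, there is a function $c$, unimodular on $H'$ and zero elsewhere, with
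$$|\mathbb E_{z\in V}\mathbb E_{x\in Z,y\in Y}\,a(z+x)b(z+y)c(y-x)e(\phi(y-x)\cdot(z+x))|\ge\delta^{O(1)}.$$
Apply Cauchy–Schwarz in $x$ and in $y$ with the weights $\nu$ and $\nu'$, whose means are $1+o(1)$. Then apply Hölder's inequality in $z$. This gives
$$\mathbb E_{x_1,x_2,y_1,y_2}\prod_{i,j}1_{H'}(y_j-x_i)\,\Bigl|\mathbb E_{z\in V}\prod_i\nu(z+x_i)\prod_j\nu'(z+y_j)\,e(\square\phi\cdot z)\Bigr|\ge\delta^{O(1)}.$$

Approximate $\rho_2$ by a trigonometric polynomial of moderate height and expand. Terms whose four characters do not sum to zero are negligible by (E3). Each remaining term is a linear phase in $z$, whose frequency is the difference of the two sides of (4).

By (E1), outside a negligible set of quadruples these frequencies are separated by any prescribed moderate amount. By (1), only the frequency nearest to $0$ then contributes. So the inner average is $O(1)$. When it is at least $\delta^{O(1)}$, that frequency is $\approx0$ and its four Fourier coefficients are at least $\delta^{O(1)}$. This proves the claim.

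**Step 2: correcting $\phi$.** Apply Step 1 with $H'=H$, and fix characters for each quadruple obtained. For given $(x_1,y_1)$, the pairs $(x,y)=(x_2,y_2)$ that occur form a bipartite graph, with edge labels $\gamma_i(x,y)$. By Cauchy–Schwarz and Hölder, for a proportion $\delta^{O(1)}$ of the tuples $(x_1,y_1,x_*,y_*,x,y)$, the last four entries span a 4-cycle of this graph.

Take the alternating sum of (4) around the cycle, and let $\partial\gamma_i$ be the alternating sum of the labels. Then $(\partial\gamma_1)[x_1]+(\partial\gamma_3)[y_1]'$ is $\approx$ one of moderately many points determined by $(x_*,y_*,x,y)$. By (E1), $\partial\gamma_1=\partial\gamma_3=0$ outside a negligible set of tuples.

Fix $x_1,y_1,x_*,y_*$ so that the set $E$ of pairs $(x,y)$ completing a cycle with $\partial\gamma_1=\partial\gamma_3=0$ has density $\delta^{O(1)}$. On $E$, the difference $\gamma_i(x,y)-\gamma_i(x,y_*)$ depends only on $y$ for $i=1,3$. So does the corresponding difference of $\gamma_2+\gamma_4=-\gamma_1-\gamma_3$, which we call $\lambda(y)$.

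For non-isolated $x$ and $h=y_*-x$, define
$$\xi(h)=\phi(h)-\gamma_h\langle h\rangle,\qquad\gamma_h=\gamma_4(x,y_*).\tag{5}$$
Subtract (4) at $(x,y_*)$ from (4) at $(x,y)$, using
$$\gamma_2[x]+\gamma_4[y]'=(\gamma_2+\gamma_4)[x]+\gamma_4\langle y-x\rangle,\qquad\lambda(y)[x]=\lambda(y)[y]'-\lambda(y)\langle y-x\rangle.$$
For some function $G$ we obtain
$$\xi(y_*-x)+G(y)\approx\phi(y-x)+(\lambda(y)-\gamma_4(x,y))\langle y-x\rangle\qquad((x,y)\in E).$$

Given $y-x$, the right side takes moderately many values. Lemma 7 therefore gives $H_1\subseteq H$, of density $\delta^{O(1)}$ in a patch, such that moderately many balls cover the defects of $\xi|_{H_1}$.

**Step 3: linearising $\xi$.** Apply Step 1 again, now with $H'=H_1$. By (5), the relation (4) also holds for $\xi$, with different admissible characters. But $\square\xi$ is a defect, so it lies in a fixed union of moderately many balls. By (E1), all four characters vanish outside a negligible set of quadruples.

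Thus $\square\xi\approx0$ for a proportion $\delta^{O(1)}$ of quadruples. Fixing $x_1,y_1$ gives
$$\xi(y_1-x)+\bigl(\xi(y-x_1)-\xi(y_1-x_1)\bigr)\approx\xi(y-x)$$
on a graph of density $\delta^{O(1)}$. Apply Lemma 7 with $J=1$, and then Lemma 8. We obtain $\tau,(\Phi,P'),h_0,\xi_0,\Xi$. The side bound $R$ will be chosen in Step 5. Put $\beta(t,u)=\Xi t\cdot\Phi u$.

**Step 4: removing $\gamma_h$.** As a function of $x$, $\langle h\rangle x$ equals $q'(x+h)-q(x)$ up to a constant. For admissible $\gamma$, (2) gives
$$\rho_2(s)e(\gamma s)=\int\rho_2(y)e(\gamma y)\rho_3(s-y)\,dy+O(\eta\delta^{-O(1)})\rho_2(s).$$
Put $b_{y'}=f'\rho_3(q'-y')$. By (3) and (5), for $h\in H_1$,
$$\iint\rho_2(y)\rho_2(y')\,|\mathbb E_{x\in V}a_y(x)b_{y'}(x+h)e(\xi(h)\cdot x)|\,dy\,dy'\ge\delta/4.$$

Choose $\kappa$ small in terms of $p$, $\tau$, $V$ and $\sup\rho_3$, independently of $R$. Translating $x$ by $\Phi u$ shows that, for every nonempty $U\subseteq P'_\kappa$,
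$$\iint\rho_2(y)\rho_2(y')\,\mathbb E_{x\in V}\mathbb E_{t\in P'}|\mathbb E_{u\in U}\tilde a(u)\tilde b(t+u)e(\beta(t,u))|\,dy\,dy'\ge\delta^{O(1)},\tag{6}$$
where $\tilde a(u)=a_y(x+\Phi u)e(\xi_0\cdot\Phi u)$ and $\tilde b(t)=b_{y'}(x+h_0+\Phi t)$.

**Step 5: symmetry.** Take $U=P'_\kappa$ and fix $x,y,y'$ for which the average over $t$ is at least $\delta^{O(1)}$. Apply Cauchy–Schwarz in $t$, which duplicates $u$ as $u'$. Substitute $t-u-u'$ for $t$, and then fix $t$. The result is
$$|\mathbb E_{u,u'\in P'_\kappa}c_1(u)c_2(u')e(\beta(u,u')-\beta(u',u))|\ge\delta^{O(1)},$$
with $|c_1|,|c_2|\le\sup\rho_3^2$. These bounds do not depend on $R$. For a large moderate $R$, Lemma 5 therefore applies. It gives a moderate $n$ such that $\|n(\beta_{ab}-\beta_{ba})\|L'_aL'_b$ is moderate for all $a,b$, where $L'_a$ are the sides of $P'$.

Put $\chi(u)=\sum_{a<b}\beta_{ab}u_au_b+\sum_a\frac12\beta_{aa}u_a^2$, choosing the halves arbitrarily. Take $U=nP'_{\kappa'}$ with $\kappa'$ sufficiently small. Then in (6) we may replace $\beta(t,u)$ by $\chi(t+u)-\chi(t)-\chi(u)$, and restrict $\tilde b$ to $P'$.

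Apply Lemma 6 with $\psi=\tilde a\,e(-\chi)1_U/|U|$, with $u_1$ unimodular on $P'$, and with $u_2=\tilde b\,e(\chi)1_{P'}$. The majorants are
$$m_1=n_1=1_{P'},\qquad m_2(t)=n_2(t)=\rho_3(q'(x+h_0+\Phi t)-y')1_{P'}(t).$$
By (E3), the average over $t$ in (6) is $\ll\|\hat\psi\|_\infty+o(1)$. This proves the theorem with the sub-box $(n\Phi,P'_{\kappa'})$. ∎

Since $4Q$ is $X/4$-regular, Theorem 9 also holds with $4Q$ in place of $Q$.

## 6. The density increment

Suppose that $[N]$ is $r$-coloured with no monochromatic $\{x,x+d,x+2d,d\}$. Let $A_1,\dots,A_{2r}$ be the colour classes and their negatives. They cover $[-N,N]\setminus\{0\}$, and none contains such a configuration.

A *state* with parameters $(D,K,w,\sigma)$ consists of the following data:

- a box $P\subseteq\mathbb Z^D$ and a homomorphism $\pi:\mathbb Z^D\to\mathbb Z$ mapping $P$ injectively into $[-N,N]$;
- a quadratic form $Q:\mathbb Z^D\to\mathbb T^K$;
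- for each $i$, a *level* $\alpha_i\ge-\eta$ in $\eta\mathbb Z$, an integer $n_i$, a polynomial $q_i=Q+\ell_i$ with $\ell_i$ linear, and a $w$-slow function $\Psi_i:\mathbb T^K\to(0,1]$.

We require, for each $i$,
$$\mathbb E_{x\in P}\bigl(1_{A_i}(n_i+\pi x)-\alpha_i\bigr)\Psi_i(2q_i(x))\ge\sigma>0.\tag{7}$$
This forces $\alpha_i<1$. The factor 2 is no restriction, because polynomials with a common quadratic part can be halved coefficientwise. It is needed for (10) below.

**Restriction.** Let $(\Phi,P')$ have image in $P_\kappa$, where $\kappa\le c\sigma/D$ for a small constant $c$. By averaging, (7) holds with $\sigma/2$ on some translate $x_i+\Phi(P')$ with $x_i\in P$. This gives a state on $P'$ with the same levels. Its map is $\pi\Phi$, its polynomials are $q_i(x_i+\Phi u)-q_i(x_i)$, and its weights are translates of the $\Psi_i$.

**Proposition 10.** Let $\eta=r^{-C}$, with $C$ a large absolute integer. Take a state that satisfies the standing assumptions and in which every $q_i$ has coefficients in $\mathbb S$. Then there is a state in which one level has risen by $\eta$ and the others are unchanged. Its box has size at least $|P|/X^2$, and its parameters are
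$$D'\le D+1/\eta,\quad K'=K+1,\quad w'=w_3/2,\quad\sigma'=\tfrac12\min\bigl(\sigma,\ \eta(w_3/2)^K/9\bigr).$$

*Proof.* Choose boxes $P^1,P^2,P^3$ of the form $P_\kappa$, each much smaller than the one before, starting from $P$. Put $\omega(d)=\rho_0(4Q(d))$. Its mean on $P^1$ is $1+o(1)$, and $d=0$ contributes $o(1)$. So for some $i$ the function $g(d)=1_{A_i}(\pi d)$ satisfies $\mathbb E_{P^1}g\omega\ge1/(3r)$.

Write $q=q_i$, $\Psi=\Psi_i$, and
$$f(x)=1_{A_i}(n_i+\pi x),\qquad\alpha=\alpha_i+\eta,\qquad f_*=\alpha-f.$$
Then $|f_*|\le1$. Consider two statements.

**(H1)** $\alpha\ge1/(4r)$.

**(H2)** For every sub-box $(\Phi,P')$ of index at most $X$ and dimension at most $D+1/\eta$, every $x\in\mathbb Z^D$, every polynomial $\chi$ of degree at most two, and every $w_3$-slow probability density $\rho$ on $\mathbb S$,
$$|\mathbb E_{u\in P'}(f_*\rho(q))(x+\Phi u)e(\chi(u))|\le2\,\mathbb E_{u\in P'}(f_*\rho(q))(x+\Phi u)+\eta.$$

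*Either failure gives the new state.* If (H2) fails, then after adding a constant to $\chi$,
$$\mathbb E_{u\in P'}((f-\alpha)\rho(q))(x+\Phi u)\,(2+\cos2\pi\chi(u))>\eta.$$
Extend $\rho$ to $\mathbb T^K$ by $y\mapsto\sup_{y'\in\mathbb S}\rho(y')e^{-\|y-y'\|/w_3}$. The function $\rho(y)(2+\cos2\pi t)$ on $\mathbb T^{K+1}$ is $w_3/2$-slow and at most $9(2/w_3)^K$. Divided by this bound, it is a weight for colour $i$ at level $\alpha$.

Append $\chi$ as a new coordinate for every colour. Restrict all colours to translates of $\Phi(P'_\kappa)$, for a sufficiently small $\kappa$ with $1/\kappa$ moderate. Absorb constant terms into the weights and halve the polynomials. This is the required state.

If (H1) fails, then $\mathbb E_{P^1}(g-\alpha)\omega\ge\eta$. The same construction works on $P^1$, with $n_i=0$, $q_i=Q$ and $\chi=0$.

We now assume (H1) and (H2) and derive a contradiction. Taking $\chi=0$ in (H2) gives
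$$\mathbb E_{u\in P'}(f_*\rho(q))(x+\Phi u)\ge-\eta.\tag{8}$$

*Choosing a centre.* For $j=0,1$ put $F_j(y)=\mathbb E_Pf_*\rho_j(2q-y)$. By (2), (7) and (E3),
$$\int_{\mathbb S}\Psi F_j\le O(\eta)\,\mathbb E_P\Psi(2q)\le O(\eta)\int_{\mathbb S}\Psi.$$
Since $F_j\ge-\eta$ by (8), some $y$ makes both $F_0(y)$ and $F_1(y)$ equal to $O(\eta)$. Subtract a half of $y$ in $\mathbb S$ from $q$. With $\nu_j=\rho_j(2q)$, we now have
$$\mathbb E_Pf_*\nu_j=O(\eta)\qquad(j=0,1).\tag{9}$$

*The main term.* Define
$$T(f_0,f_1,f_2)=\mathbb E_{x\in P,d\in P^1}\,g(d)\sqrt{\omega(d)\nu_0(x)}\,f_0(x)\,(f_1\nu_1)(x+d)\,(f_2\nu_1)(x+2d).$$
By hypothesis $T(f,f,f)=0$.

We have $q(x+2d)=2q(x+d)-q(x)+2Q(d)$. Also $q(x+d)$ is $B(x,d)$ plus functions of $x$ alone and of $d$ alone. By (E2), in $T(f_0,1,1)$ we may therefore replace $\nu_1(x+d)\nu_1(x+2d)$ by $k(4Q(d)-2q(x))$, where
$$k(s)=\int\rho_1(y)\rho_1(2y+s)\,dy.$$
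This is an even, $w_1$-slow probability density. By (2), $k*\sqrt{\rho_0}=(1+O(\eta))\sqrt{\rho_0}$.

Put $W_d(x)=\sqrt{\nu_0(x)}\,k(4Q(d)-2q(x))$. By (E3),
$$\mathbb E_xW_d(x)=(1+O(\eta))\sqrt{\omega(d)}+o(1),\qquad\mathbb E_d\sqrt{\omega(d)}\,W_d(x)=(1+O(\eta))\nu_0(x)+o(1).$$
Hence $T(1,1,1)=\mathbb Eg\omega+O(\eta)$. By (8), $\mathbb E_xf_*W_d\ge-2\eta\sqrt{\omega(d)}$. So we may replace $g$ by 1 in an upper bound, and (9) gives
$$T(f_*,1,1)\le\mathbb E_Pf_*\nu_0+O(\eta)=O(\eta).$$
It follows that $T(f,1,1)\gg r^{-2}$.

Now
$$0=T(f,f,f)=\alpha^2T(f,1,1)-\alpha T(f,f_*,1)-T(f,f,f_*).$$
So one of the last two counts is $\gg r^{-4}$. Let $j\in\{1,2\}$ be the position of $f_*$ in that count, and let $j'=3-j$.

In position $j$, use $\nu_1=(1+O(\eta))\int\rho_1(2y)\rho_2(q-y)\,dy$. Cauchy–Schwarz in $y$ and $d$ gives
$$r^{-8}\ll\int\rho_1(2y)\,\mathbb E_{x,x'\in P,\ d\in P^1}\prod_{l=0}^2b_l(x+ld)\,b_l(x'+ld)\,dy,$$
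where $b_j=f_*\rho_2(q-y)$, $|b_{j'}|\le\nu_1$ and $|b_0|\le\sqrt{\nu_0}$.

*Reduction to Theorem 9.* Put $(\iota,\iota')=(1,-2)$ if $j=1$, and $(\iota,\iota')=(-2,1)$ if $j=2$. Take $h,v\in P^2$ and $z\in P^3$. Translate $x$ by $2(z+v)$ and $x'$ by $2(z+v)+\iota h$. Translate $d$ by $-z-2v$ if $j=1$, and by $-2z-v$ if $j=2$. The progression becomes
$$x_0=x+2(z+v),\qquad x_j=x+jd+\iota z,\qquad x_{j'}=x+j'd+\iota'v.$$

Fix $y,x,x',d,h$ and put $t=x'-x+\iota h$. Define $c_l(\cdot)=b_l(\cdot)b_l(\cdot+t)$ and $\ell(\cdot)=q(\cdot+t)-q(\cdot)$. We must bound $\mathbb E_{z,v}\prod_lc_l(x_l)$. Since $\ell$ is affine,
$$2\ell(x_{j'})-\iota'\ell(x_0)\in\{\ell(x_j),\ 4\ell(x_j)\}.\tag{10}$$

Let $s=1+\rho_1*\rho_1$. This function is $w_1$-slow and has integral 2. Set
$$u_1(v)=c_{j'}(x_{j'})\,s(2\ell(x_{j'}))^{-1/2},\qquad u_2(v+z)=c_0(x_0)\,s(\iota'\ell(x_0))^{1/2}.$$
Restrict $u_1$ to $P^2$, and $u_2$ to a patch containing $P^2+P^3$ of size at most $2|P^2|$. By (10),
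$$|c_{j'}(x_{j'})c_0(x_0)-u_1u_2|\le\zeta(z)|u_1u_2|,\qquad\zeta(z)=e^{2\|\ell(x_j)\|/w_1}-1.$$

Put $\mu_1=\rho_1(2q)\rho_1(2q+2\ell)$, evaluated at $x_{j'}$, and $\mu_0=(\rho_0(2q)\rho_0(2q+2\ell))^{1/2}$, evaluated at $x_0$. In Lemma 6 take
$$m_1=\mu_1,\qquad n_1=\mu_1/s(2\ell),\qquad m_2=\mu_0\,s(\iota'\ell),\qquad n_2=\mu_0.$$
With $\ell$ fixed, the average of $n_1$ or $n_2$ over the value of $q$ is at most 1. So (E3) supplies the required functions $e_1,e_2$. By (E4) and (2), for all but a negligible set of $h$,
$$\mathbb Em_1\le3,\qquad\mathbb Em_2\le3,\qquad\mathbb E_z|c_j|\le1+o(1),\qquad\mathbb E_z|c_j|\zeta\ll\eta.$$

Apply Lemma 6 to $(c_j,u_1,u_2)$ and to $(|c_j|\zeta,|u_1|,|u_2|)$, with the first function normalised on $P^3$. Averaging the resulting bounds yields
$$r^{-8}\ll\eta+\int\rho_1(2y)\,\mathbb E_{x,x',d}\,\Delta\,dy,\tag{11}$$
where
$$\Delta=\mathbb E_{h\in P^2}\sup_\theta\bigl|\mathbb E_{z\in P^3}b_j(x+jd+\iota z)\,b_j(x'+jd+\iota(z+h))\,e(\theta\cdot z)\bigr|\le2.$$

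*The contradiction.* Put $m=\mathbb E_{z\in P^3}b_j(x+jd+\iota z)$. By (8), $m\ge-\eta$. By (9), the mean of $m$ under the probability measure in (11) is $O(\eta)$.

Suppose that $\Delta\ge\delta$. Apply Theorem 9 to the polynomials $q(x+jd+\iota z)-y$ and $q(x'+jd+\iota z)-y$ in $z$, whose quadratic part is $\iota^2Q$. Bound its conclusion by (H2), applied to the sub-box $(\iota\Phi,P')$. Since $\rho_2*\rho_3=(1+O(\eta))\rho_2$, we obtain
$$\delta^{O(1)}\le2m+O(\eta).$$

By Markov's inequality, the event $\Delta\ge\delta$ therefore has probability $O(\eta\delta^{-O(1)})$. So (11) gives $r^{-8}\ll\delta+\eta\delta^{-O(1)}$. Take $\delta=r^{-C_1}$ and $\eta=\delta^{C_2}$, with $C_1,C_2$ large absolute integers. This is a contradiction. ∎

## 7. Proof of Theorem 2

**Lemma 11.** Take a state, and suppose that $p\ge2$ bounds $r$, $K$, $D+2rK$, $\log(1/w)$ and $\log(16^{K+1}/\sigma)$. Let $X\ge e^p$. There is a state with the same levels, $K$ and $w$, in which all $q_i$ have coefficients in a closed connected subgroup $\mathbb S$ and $Q$ is $X$-regular. Here $D$ rises by at most $2rK$, $\sigma$ falls by a factor of at most $16^{K+1}$, and $|P|$ falls by a factor of at most $X^{p^{O(1)}}$.

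*Proof.* Maintain linearly independent vectors $\lambda_1,\dots,\lambda_j\in\mathbb Z^K$ of norm at most $X$. All coefficients will lie in the identity component $\mathbb S$ of their common kernel. Start with $j=0$. Throughout, $\kappa=X^{-p^{O(1)}}$ is sufficiently small.

First use Lemma 4, with no frequencies, to restrict to a sub-box with all sides at least $X$. If $Q$ is now regular, stop. Otherwise $\lambda Q$ is $X$-major for some $\lambda$ of norm at most $X$ that is nonzero on $\mathbb S$. This $\lambda$ is independent of $\lambda_1,\dots,\lambda_j$. Some $n\le X^{D^2}$ satisfies $\|n\lambda Q_{ab}\|\le nX/(L_aL_b)$ for all $a,b$.

Apply Lemma 4 to the $2r$ frequencies $n\lambda\ell_i$, and restrict to $(n\Phi,P')$. The new polynomials are
$$q_i'(u)=n^2Q(\Phi u)+nB(x_i,\Phi u)+n\ell_i(\Phi u),\qquad x_i\in P.$$
Thus $\lambda q_i'$ is congruent coefficientwise to a real polynomial $s_i$ with $|s_i|\ll n^2D^2X\kappa$ on $P'$. The $s_i$ have no constant term and share a quadratic part.

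By Cramer's rule there is $v\in\mathbb R^K$, annihilated by $\lambda_1,\dots,\lambda_j$, with $\lambda\cdot v=1$ and $\|v\|_\infty\le(KX)^K$. Replace $q_i'$ by $q_i'-s_iv$. Since the weights are $w$-slow and $\kappa$ is small, this at most halves $\sigma$.

All coefficients now lie in the common kernel of $\lambda_1,\dots,\lambda_j,\lambda$, which has $n'\le(KX)^K$ components. Restricting to $n'P'_\kappa$ puts them in its identity component.

Each pass lowers $\dim\mathbb S$, raises $D$ by at most $2r$, and divides $\sigma$ by at most 16. There are at most $K$ complete passes. ∎

*Proof of Theorem 2.* Fix $\eta$ as in Proposition 10. Start with $P=[-N,N]$, $\pi$ the identity, $K=1$, $Q=q_i=0$, $n_i=0$, $\Psi_i=1$, $\alpha_i=-\eta$, $w=1$ and $\sigma=\eta$.

Alternate Lemma 11 and Proposition 10. Each round raises a level by $\eta$, and all levels stay below 1. So it is impossible to complete $t_*=4r/\eta$ rounds.

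During the first $t_*$ rounds the parameters are bounded in the following order.

1. We have $K\le t_*+1$.
2. Each round multiplies $w$ by $\frac12(\eta/100K)^4$. Hence $\log(1/w)\le r^{O(1)}$.
3. Each round raises $D$ by at most $2rK+1/\eta$. Hence $D\le r^{O(1)}$.
4. Each round replaces $\sigma$ by at least $\frac12\min(16^{-K-1}\sigma,\ \eta(w_3/2)^K/9)$. Hence $\log(1/\sigma)\le r^{O(1)}$.

None of these bounds involves $X$. We may therefore fix one $p=r^{O(1)}$ that is valid throughout, and then set $X=\exp(p^{C_*})$.

Over $t_*$ rounds, $|P|$ falls by a factor of at most $X^{t_*p^{O(1)}}=\exp(r^{O(1)})$. If $N\ge\exp(r^C)$ with $C$ large, then $|P|>1$ at every stage, so $D\ge1$ and the standing assumptions hold. All $t_*$ rounds can then be completed, which is a contradiction. ∎
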